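# Space-time chaos in the cubic complex Ginzburg–Landau equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the unforced cubic complex Ginzburg–Landau equation on the line has positive topological entropy per unit length for a nonempty open set of parameters. For the same parameters, the entropy of the periodic problem grows at least linearly with the period. The proof uses no numerics.

## 1. Introduction

The standard model of an extended dynamical system is
$$u_t=(1+i\alpha)u_{xx}+u-(1+i\beta)|u|^2u,\qquad x\in\mathbb R. \tag{1}$$
Its attractor consists of the solutions that are bounded on $\mathbb R^2$. Let $\mathcal N(\Lambda,T,\delta)$ be the largest number of such solutions that are pairwise $\delta$-separated in the sup norm on $[0,\Lambda]\times[0,T]$. The topological entropy per unit length is
$$h_{\rm top}=\lim_{\delta\to0}\lim_{\Lambda\to\infty}\frac1\Lambda\lim_{T\to\infty}\frac1T\log \mathcal N(\Lambda,T,\delta).$$
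Collet and Eckmann [CE] proved that it exists and is finite. Bonanno and Collet [BC] identified it with the supremum, over invariant measures, of the Kolmogorov complexity per unit time and length. Neither result decides whether these quantities are ever nonzero for (1).

**Previous results.** The entropy vanishes for formally gradient systems [Z]. It is positive for specially constructed reaction–diffusion systems (Mielke–Zelik [MZ]) and for a Swift–Hohenberg equation with space-time periodic forcing (Zelik–Mielke [ZM]). The strongest result I know for an autonomous homogeneous equation is due to Turaev and Zelik [TZ]. They treat a *quintic* Ginzburg–Landau equation with a stable zero state and an added constant that *breaks the phase symmetry*. Their construction uses both the stable zero state and the broken symmetry, and (1) has neither. Results on temporal chaos on a fixed circle (see [L]) give no bound that grows with the length. To my knowledge, positivity for (1) was not known for any $(\alpha,\beta)$.

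**Theorem.** *There are $\beta_0$ and a continuous function $\alpha_0$ such that the following holds for all $(\alpha,\beta)$ in an open dense subset of $\{\beta>\beta_0,\ \alpha>\alpha_0(\beta)\}$.*

*(a) Equation (1) has $h_{\rm top}>0$.*

*(b) There is $c>0$ such that, for all large $\Lambda$, the flow on the attractor of the $\Lambda$-periodic problem has topological entropy at least $c\Lambda$.*

By the variational principle of [BC], equation (1) then has a space-time invariant measure of positive complexity per unit time and length. The chaotic set we construct is unstable, and we make no claim about typical initial data.

**Outline.** We work near a plane wave that is barely stable. Its perturbations obey a second Ginzburg–Landau equation, which has a stable zero state (§2). In that equation we construct a cluster of sixteen pulses whose mass can be made high or low at will in successive time intervals (§§3–5). We then place such clusters on a sparse lattice (§6). They do not decouple, because each one emits an undamped phase disturbance proportional to its mass. We use some of the choices to cancel these disturbances. The remaining choices give the entropy.

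Spending symbols to arrest a neutral drift is an idea of [TZ], related to the blenders of Bonatti and Díaz. We also use weak pulse interaction as in [ZM], Wright's splitting into one equation per pulse [Wr], Lin's method [Lin], and Schneider's mode filters [S].

**Notation.** $\mathcal X^s$ is the space of $B$ with $\langle x\rangle^2B\in C_b^s(\mathbb R)$, uniformly continuous if $s=0$. The symbol $\tilde O$ allows powers of the logarithm of the small parameter.

## 2. A plane wave at threshold

Put $d=1+i\alpha$, $\rho=1-q^2$ and $n=\rho(1+i\beta)$. The substitution $u=\sqrt\rho\,e^{iqx-i(\alpha q^2+\beta\rho)t}e^w$ gives
$$w_t=d(w_{xx}+2iqw_x+w_x^2)-n(e^{w+\bar w}-1)=:Lw+N(Jw), \tag{2}$$
where $Jw=(\operatorname{Re}w,w_x)$ and $N$ vanishes to second order at $0$. We regard $w$ as $\mathbb R^2$-valued. On the Fourier coefficients of $(w,\bar w)$, the operator $L$ acts by
$$L(k)=\begin{pmatrix}-d(k^2+2qk)-n&-n\\-\bar n&-\bar d(k^2-2qk)-\bar n\end{pmatrix}.$$
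In this section $\alpha\to\infty$, locally uniformly in $\beta>0$. Finite-wavelength instabilities of plane waves are classical; see [MV].

**Lemma 1.** *There are $q_c=2^{-1/2}+O(\alpha^{-2})$ and $k_c=-q_c+O(\alpha^{-2})$ with the following property. At $q=q_c$ all eigenvalues of $L(k)$ have negative real part, except for a simple eigenvalue $\lambda_0=0$ at $k=0$, a simple imaginary eigenvalue $\lambda_1$ at $k_c$, and its conjugate at $-k_c$. Near these points,*
$$\lambda_0=-2iq(\alpha-\beta)k-D_0k^2+O(k^3),\qquad \lambda_1=-d(k^2+2qk)-n+O(1/\alpha).$$
*Here $D_0>0$, and the last remainder is analytic in $(k,q,\beta,1/\alpha)$.*

*Proof.* The eigenvalues are $-2i\alpha qk-R\pm\sqrt Z$, with $R=k^2+\rho$ and $Z=(2qk+i\alpha k^2+i\beta\rho)^2+|n|^2$. Both have negative real part if and only if $\operatorname{Re}Z+(\operatorname{Im}Z)^2/4R^2<R^2$. With $s=k^2$ and $y=(\alpha-\beta)s/(s+\rho)$, this condition reads
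$$F:=(s+\rho)^2-4q^2s-\rho^2\frac{1+\beta^2}{1+(\beta+y)^2}>0 .$$
Let $q^2$ be near $1/2$. For $s\le s_0(\beta)$ and large $\alpha$ we have $F\ge-2s+c_\beta\min(y,1)\ge s$, which also gives $D_0>0$. For $s\ge s_0$,
$$F=(s+1-3q^2)^2+4q^2(1-2q^2)+O(\alpha^{-2}),$$
with the remainder estimated in $C^2$. So $F$ has a unique nondegenerate minimum there, and its value crosses zero at some $q_c$.

Near $k_c$ the diagonal entries of $L(k)$ differ by $-2i\alpha k^2+O(1)$, which gives $\lambda_1$. At $k=0$ the right null vector is $w=i$ and the left one is $w\mapsto\operatorname{Im}((1-i\beta)w)$, which gives $\lambda_0'(0)$. ∎

We pass to the frame moving with the group velocity $c_g=i\partial_k\lambda_1(k_c)=O(1/\alpha)$, and keep the notation $L,\lambda_0,\lambda_1$. The phase mode now has velocity $V=2q(\alpha-\beta)-c_g>0$. For $q=q_c-\varepsilon^2$,
$$\lambda_1(k_c+K)=i\omega_c-\varepsilon^2\sigma-d_*K^2+O(|K|^3+\varepsilon^2|K|+\varepsilon^4),$$
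where $\omega_c$ is real, $d_*=d+O(1/\alpha)$ and $\operatorname{Re}\sigma=4q_c+O(1/\alpha)>0$.

Let $E,E^*$ be right and left eigenvectors for $\lambda_1$, with $E^*E=1$. Let $E_0,E_0^*$ be those for $\lambda_0$, extending the null vectors above. Normalize $E$ so that $Ez+\text{c.c.}$ is the complex number $z+\eta\bar z$. Then
$$\eta=-n/\big(2dk_c^2+2n+O(1/\alpha)\big).$$
For a slowly modulated wave $z\propto e^{i(k_cx+\omega_ct)}$, we remove the quadratic terms of (2) with the corrector
$$w^{(2)}=h_2z^2+h_{-2}\bar z^2+h_0|z|^2+i\frac\kappa V\int_{-\infty}^x|z|^2,\qquad h_0,\kappa\in\mathbb R. \tag{3}$$
The coefficients of $z^2$ and $\bar z^2$ give $2dk_c^2h_2=-dk_c^2+O(1)$ and $6dk_c^2h_{-2}=O(1)$. Thus $h_2=-\frac12+O(1/\alpha)$ and $h_{-2}=O(1/\alpha)$. The coefficient of $|z|^2$ gives
$$2nh_0+(2qd-ic_g)\kappa/V=2dk_c^2\eta-n|1+\eta|^2 .$$
Applying $\operatorname{Im}((1-i\beta)\,\cdot\,)$, we find
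$$\kappa=2k_c^2\operatorname{Im}\big((1-i\beta)d\eta\big)=-\frac{1+\beta^2}{2\alpha}+O(\alpha^{-2})\neq0,\qquad h_0=-1+O(1/\alpha).$$
The coefficient of $|z|^2z$ in $N$ is now
$$4dk_c^2h_2\eta-2dk_c\kappa/V-n(2h_0+h_2+\tfrac12)+O(1/\alpha)=3n+O(1/\alpha).$$
That of $|z|^2\bar z$ is $O(1)$, and $E^*$ gives it weight $O(1/\alpha)$. So $E^*$ maps the resonant cubic term to $g|z|^2z$, with $g=3n+O(1/\alpha)$. This defines the *amplitude equation*
$$B_t=d_*B_{xx}-\sigma B+g|B|^2B, \tag{4}$$
whose relation to (2) is made exact in §6.

Define $\delta$ and $\nu=1+i\gamma$ by $d_*/|d_*|=ie^{-i\delta}=:d_1$ and $\arg\nu(\nu+1)=\arg(g/d_*)$. Then
$$\delta=\alpha^{-1}+O(\alpha^{-2}),\qquad \arctan\gamma+\arctan(\gamma/2)=-\arctan(1/\beta)+O(1/\alpha). \tag{5}$$
Hence $\gamma<0$ and $\operatorname{Re}(d_1\nu^2)>0$. Rescaling $x,t,B$ and passing to a uniformly rotating frame turns (4) into
$$B_t=d_1\big(B_{xx}-\nu^2B+G|B|^2B\big),\qquad G=\nu(\nu+1). \tag{6}$$

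## 3. Steerable systems

Consider an evolution equation $\dot y=F(y)+e(t)$ with a continuous forcing $e$, and a real observable $M(y)$.

**Definition 2.** The system is *steerable* if there exist

- a compact convex neighbourhood $U$ of $0$ in a finite-dimensional normed space, a nonempty metric space $Z$, and a Lipschitz map $\iota$ from $U\times Z$ to the phase space,
- constants $T,e_0,M_0,\lambda>0$, $K\ge1$ and $\bar M$, with $\lambda K<1/8$ and $2K\operatorname{diam}U<1$,

such that for every $\zeta_0\in Z$ and every sign $o=\pm1$ there is a *move*. A move assigns to all data $\xi'\in U$, $\zeta\in Z$ and $e$, with $\operatorname{dist}(\zeta,\zeta_0)\le1$ and $\|e\|_\infty\le e_0$, points $\xi\in U$, $\zeta'\in Z$ and a solution with
$$y(0)=\iota(\xi,\zeta),\qquad y(T)=\iota(\xi',\zeta').$$
We require the following, uniformly over all moves, where $|\Delta\cdot|$ denotes the distance between two values in the same move.

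- **(S1)** The solution is bounded, and is Lipschitz in the data, in the sup norm on $[0,T]$.
- **(S2)** $|\Delta\xi|\le\lambda(|\Delta\xi'|+|\Delta\zeta|)+C\|\Delta e\|$ and $|\Delta\zeta'|\le K(|\Delta\xi'|+|\Delta\zeta|)+C\|\Delta e\|$.
- **(S3)** $\sup\big|T^{-1}\int_0^TM\,dt-\bar M-oM_0\big|<M_0/10$.

One should think of $\xi$ as the unstable coordinates and of $\zeta$ as the stable and neutral ones. All our systems commute with a simultaneous rotation of all phases, and we allow the definition to hold in a uniformly rotating frame.

**Lemma 3 (slow–fast inheritance).** *Let $y\in\mathbb R^N\times\mathbb T^N$, let $v$ lie in a Banach space, and consider*
$$\dot y=\mu[f(y,v)+o(1)],\qquad \dot v=A(y)v+h(y)+o(1),$$
*with observable $\mathrm{const}+\mu[M(y,v)+o(1)]$. Assume that:*

- *$f,h,M$ are smooth, and $f,M$ are affine in $v$;*
- *the errors tend to zero on bounded sets as $\mu\to0$, those in the equations together with their Lipschitz constants;*
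- *$A(y)$ is a fixed sectorial operator plus a bounded operator smooth in $y$, has no imaginary spectrum, and has a finite-dimensional unstable space with a smooth basis.*

*Put $v_*=-A^{-1}h$. If $\dot y=f(y,v_*(y))$ is steerable with observable $M(y,v_*(y))$, then so is the full system for small $\mu$.*

*Proof.* Write $v=v_*(y)+\eta\hat v$ with a small constant $\eta$. Then $\dot{\hat v}=A(y)\hat v+o(1)$. Let $P^s(y),P^u(y)$ be the spectral projections.

Along any bounded path with $|\dot y|\le C\mu$, the equation $\dot{\hat v}=A(y)\hat v$ has a uniform exponential dichotomy whose projections are $o(1)$-close to $P^s,P^u$ [H, §§7.4, 7.6]. So $\dot{\hat v}=A(y)\hat v+F$ has a unique solution on $[0,T/\mu]$ with prescribed $P^s\hat v(0)$ and $P^u\hat v(T/\mu)$. It is bounded by $C(\text{data}+\|F\|)$. Its outgoing components $P^u\hat v(0)$ and $P^s\hat v(T/\mu)$ are bounded by $C\|F\|+o(1)\cdot\text{data}$.

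Append to $\xi$ the coordinates of $P^u\hat v$. Append to $\zeta$ a vector whose image under $P^s(y)$ is $P^s\hat v$; at the final time take $P^s\hat v$ itself. Restrict both to balls of radius $\eta$, and use sum metrics.

Given paths $(y,\hat v)$ with $\|\hat v\|\le C\eta$, define a new $\hat v$ by the linear problem above. Define a new $y$ by the move of the reduced system, in the time $\mu t$, with forcing $f(y,v)-f(y,v_*)+o(1)$. By (S1), this map has Lipschitz constant $O(\eta)+o(1)$. Its fixed point is the required move.

The outgoing components are $o(1)$, so they lie in the balls, and their Lipschitz constants are $O(\eta)+o(1)$. Thus $\lambda$, $K$, $\operatorname{diam}U$ and the relative error in (S3) change by $O(\eta)+o(1)$, and the strict inequalities persist. Choose $\eta$, then $\mu$, and finally $e_0$ so small that an external forcing is absorbed in the errors. ∎

## 4. Chains of pulses

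Let $\nu=1+i\gamma$ with $\gamma<0$ small. For positions $x_1,\dots,x_N$ and phases $\theta_1,\dots,\theta_N$ put
$$R_j^\pm=\exp\big(\mp\nu(x_{j\pm1}-x_j)+i(\theta_{j\pm1}-\theta_j)\big),\qquad R_1^-=R_N^+=0.$$
The system $\mathcal S_N(a,b,c)$ and its observable are
$$\dot x_j=\operatorname{Re}a(R_j^+-R_j^-),\quad \dot\theta_j=\operatorname{Im}b(R_j^++R_j^-),\quad M=\sum_j\operatorname{Re}c(R_j^++R_j^-),$$
where Re and Im apply to the whole product. The shift $x_j\mapsto x_j+jr$ multiplies $a,b,c$ by $e^{-\nu r}$. After rescaling time and $M$, only the ratios
$$\hat b=b/a=:m(1+ik\gamma),\qquad \hat c=c/a\qquad(m,k\in\mathbb R)$$
matter, so we may take $a=i$. Below, $\varrho$ is a large multiple of $2\pi/|\gamma|$, and $\mu=e^{-\varrho}=e^{-\nu\varrho}$.

### 4.1 One pair

Let $r=x_2-x_1$ and $\phi=\theta_2-\theta_1$, and let $X,\Theta$ be the mean position and mean phase. Then
$$\begin{aligned}\dot r&=-2e^{-r}\sin\gamma r\,\cos\phi,&\dot\phi&=-2me^{-r}(\sin\gamma r-k\gamma\cos\gamma r)\sin\phi,\\ \dot X&=-e^{-r}\cos\gamma r\,\sin\phi,&\dot\Theta&=me^{-r}(\cos\gamma r+k\gamma\sin\gamma r)\cos\phi .\end{aligned} \tag{7}$$
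With $r_*=\pi/|\gamma|$, consider the equilibria
$$P_0=(0,0),\quad P_1=(r_*,0),\quad P_2=(r_*,\pi),\quad P_3=(0,\pi),$$
and put $(\omega_0,\omega_1,\omega_2,\omega_3)=(1,-e^{-r_*},e^{-r_*},-1)$. At $P_l$ the eigenvalues are $-2\gamma\omega_l$ in $r$ and $2mk\gamma\omega_l$ in $\phi$. Moreover $\dot\Theta=m\omega_l$ and $M=-2\omega_l\operatorname{Im}\hat c$ there.

If $mk>0$, these points are saddles and form a heteroclinic cycle $P_0\to P_1\to P_2\to P_3\to P_0$ along coordinate lines. On the $r$-connections $X$ is constant. On the $\phi$-connections $dX/d\phi=-1/(2mk\gamma)$, and $\phi$ may change by either $\pi$ or $-\pi$. So one circuit can shift $X$ by either of $\pm X_*$, where $X_*=\pi/(mk|\gamma|)$.

Suppose a second pair rests at $P_l$, far to the right. It adds $(\operatorname{Re}aR_2^+,\operatorname{Im}bR_2^+)$ to $(\dot r,\dot\phi)$. The resulting splitting of a connection is governed by the Melnikov integral
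$$I=\int_{\mathbb R}\exp\Big(-\int_0^t\mathsf n+\nu x_2(t)-i\theta_2(t)+im\omega_lt\Big)dt,$$
where $\mathsf n$ is the linearized growth rate of the coordinate normal to the connection. By reflection, the same integrals govern a pair forced from the left. There are finitely many of them, and they are continuous in $(\gamma,k,m)$.

**Lemma 4.** *Let $1\le|k|\le20$ and let $|\gamma|$ be small. On the half-line $mk>0$, each $I$ is analytic in $m$ and not identically zero.*

*Proof.* On an $r$-connection, $r(t)$ does not depend on $m$. Up to a nonzero factor, $I=\int e^{\nu r/2+mH(t)}dt$, with $H$ independent of $m$. As $t\to\pm\infty$, $H'$ converges exponentially to
$$H_\pm=-2k\gamma\omega_\pm+i(\omega_l-\omega_\pm),$$
where $\pm$ labels the two end saddles. As $m\to0$,
$$mI\to e^{\nu r_-/2}/H_--e^{\nu r_+/2}/H_+ .$$
The term from $r=0$ has modulus at most $1/(2|k\gamma|)$. The term from $r=r_*$ has modulus at least $e^{\pi/(2|\gamma|)}/3$. So the limit is nonzero.

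On a $\phi$-connection put $\omega=e^{-r}\cos\gamma r$, $p=1/(mk)$ and $\varkappa=1/(2k\gamma)$, and use $2mk\gamma\omega t$ as the time. Then $\cos\phi=-\tanh t$ and, up to a nonzero factor,
$$I=\int(\operatorname{sech}t)^{p-i\varkappa}\,e^{-(p\nu/2\gamma+i/2)\phi(t)}\,e^{i\varkappa\omega_lt/\omega}\,dt .$$
This is holomorphic in $\operatorname{Re}p>0$. Let $p\to p_*=i\varkappa(1+\omega_l/\omega)$. The end $t=+\infty$ contributes a nonzero multiple of $(p-p_*)^{-1}$. The other end stays bounded, because its exponent tends to $2i\varkappa\omega_l/\omega\ne0$. So $I\not\equiv0$. ∎

### 4.2 Two pairs

**Proposition 5.** *If $mk>0$, $\operatorname{Im}\hat c\ne0$ and all the integrals $I$ are nonzero, then $\mathcal S_4$ is steerable.*

*Proof.* Offset the pair $(3,4)$ from the pair $(1,2)$ by $\varrho$. Let $p$ collect the two copies of $(r,\phi)$, and let $Y$ collect the two centres and $\theta_1,\theta_3$. Then
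$$\dot p=f(p)+O(\mu),\qquad \dot Y=h(p)+O(\mu),$$
with $f,h$ given by (7). We allow a forcing of size $e_0=\mu^2$.

At $(P_0,P_2)$, let $\xi$ be the unstable coordinates of $p$. Let $\zeta$ consist of the stable coordinates and $Y$. Define $U$ and $Z$ by bounding the stable and unstable coordinates by $\mu^{2/3}$ and the centres by $X_*+2$.

*Itinerary.* The pairs advance around the cycle alternately, through the states
$$02,\ 12,\ 13,\ 23,\ 20,\ 30,\ 31,\ 01,\ 02,$$
where $jl$ stands for $(P_j,P_l)$. They never occupy the same saddle, so their frequencies always differ. Choose the $\phi$-connections so that each centre shifts by $-X_*$ if it is nonnegative at $\zeta_0$, and by $X_*$ otherwise.

Take $T=|\log\mu|^3$. The transition times $t_1,\dots,t_8$ will leave a stay of $|\log\mu|^2+O(1)$ at every state but one. The long stay is at the first state $02$ or at $13$, according to the sign $o$. At these states $M=\mp2(1+e^{-r_*})\operatorname{Im}\hat c$. So any solution following the itinerary satisfies (S3), with $\bar M=0$.

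*Linear problem.* Let $p^0$ be the concatenation of the connections centred at the $t_l$, formed by adding their increments. It solves $\dot p=f(p)$ up to $O(\mu^\infty)$. Along each connection, $d/dt-Df$ has index zero, with kernel spanned by the tangent vector and cokernel spanned by a decaying adjoint solution $\psi_l$. Fix bumps $\varphi_l$ with $\int\psi_l\cdot\varphi_l=1$. By Lin's lemma [Lin], the problem
$$\dot v=Df(p^0)v+F-\sum_lJ_l\varphi_l(t-t_l)$$
has a unique solution $(v,J_1,\dots,J_8)$ with prescribed stable part at $0$, prescribed unstable part at $T$, and one linear phase condition near each $t_l$. The solution operator and its $t_l$-derivatives are uniformly bounded. Up to operators of size $O(\mu^\infty)$, we have $J_l=\int\psi_l(t-t_l)\cdot F$, and the outgoing components of $v$ depend only on $F$.

*Nonlinear problem.* For $p=p^0+v$ we have $F=O(\mu+|v|^2)$. The contraction principle gives $v=O(\mu^{2/3})$ and $Y=Y(0)+\int h(p^0)+\tilde O(\mu^{2/3})$. The $t_l$-derivatives of $v$ and of this last error are $\tilde O(\mu^{2/3})$. Hence
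$$J_l/\mu=\mathsf a_l\sin\vartheta_l+\tilde O(\mu^{1/3}).$$
The error has Lipschitz constant $\tilde O(\mu^{1/3})$ in the transition times and $\tilde O(\mu^{-1/3})$ in $(\xi',\zeta)$.

The amplitude $\mathsf a_l$ depends only on the initial centres, and is bounded below because $I\ne0$. The phase $\vartheta_l$ is affine in $(Y(0),t_1,\dots,t_l)$. Its $t_l$-derivative is, up to sign, the difference of the two frequencies just before $t_l$, which is nonzero.

So the leading system is triangular and nondegenerate. At $\zeta_0$, choose successively $\vartheta_l\in\pi\mathbb Z$, moving each $t_l$ by $O(1)$. Keep these values of $\vartheta_l$ for all $\zeta$ within distance $1$. A second contraction then solves $J_1=\dots=J_8=0$, with times that are $\tilde O(\mu^{-1/3})$-Lipschitz in $(\xi',\zeta)$. This gives a true solution.

Its outgoing components are $O(\mu)$, and its final centres are bounded by $\max(X_*+1,2)+o(1)$. So $\xi\in U$ and $\zeta'\in Z$. At fixed times $\xi$ is $\tilde O(\mu^{2/3})$-Lipschitz in $(\xi',\zeta)$, and it is $\tilde O(\mu)$-Lipschitz in the times. Thus (S1) and (S2) hold with $\lambda=\tilde O(\mu^{2/3})$ and $K=\tilde O(\mu^{-1/3})$. Both $\lambda K$ and $K\operatorname{diam}U$ tend to zero with $\mu$. ∎

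### 4.3 Pairs as new pulses

The pulses of (6) will have $mk<0$. We reverse this sign by treating bound pairs as pulses.

**Lemma 6.** *Let $mk\neq0$ and put*
$$2a'=a-\frac{ib}{\operatorname{Im}\hat b},\qquad 2b'=b-\frac{ia}{\gamma}\operatorname{Re}(\nu\hat b),\qquad c'=c+\frac a\gamma\operatorname{Im}(\nu\hat c).$$
*If $\mathcal S_N(a',b',c')$ is steerable, then so is $\mathcal S_{2N}(a,b,c)$.*

*Proof.* Place $N$ pairs near $P_0$, with successive offsets $\varrho$. Give them internal coordinates $(\mu r_j,\mu\phi_j)$, and use the frame rotating at rate $m$. Form $R_j^\pm$ from the centres $X_j$ and mean phases $\Theta_j$. Linearizing (7) gives, up to $O(\mu)$,
$$\begin{aligned}\dot r_j&=-2\gamma r_j+\operatorname{Re}a(R_j^++R_j^-),&\dot\phi_j&=2(\operatorname{Im}\hat b)\phi_j+\operatorname{Im}b(R_j^+-R_j^-),\\ \dot X_j/\mu&=-\phi_j+\tfrac12\operatorname{Re}a(R_j^+-R_j^-),&\dot\Theta_j/\mu&=-\operatorname{Re}(\nu\hat b)r_j+\tfrac12\operatorname{Im}b(R_j^++R_j^-).\end{aligned}$$
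Also $M=\mathrm{const}+\mu\sum_j[2\operatorname{Im}(\nu\hat c)r_j+\operatorname{Re}c(R_j^++R_j^-)]+O(\mu^2)$. Solving $\dot r_j=\dot\phi_j=0$ and substituting gives $\mathcal S_N(a',b',c')$. Apply Lemma 3. ∎

Explicitly,
$$\frac{2a'}a=\frac{-i}{k\gamma}(1+2ik\gamma),\qquad \hat b'=mk\,\frac{1+i\gamma-2k\gamma^2}{1+2ik\gamma}.$$
For $k$ bounded and bounded away from zero, this yields
$$m'=mk(1+O(\gamma^2)),\qquad k'=1-2k+O(\gamma^2). \tag{8}$$
Both $m'/m$ and $k'$ depend only on $(\gamma,k)$.

If $\arg\hat c\to\pi/2\pmod\pi$ as $\gamma\to0$, the same holds for $\hat c'$. Indeed $c'/a$ is then asymptotically real, while $a'/a$ is asymptotically imaginary.

## 5. The amplitude equation is steerable

**Proposition 7.** *For $\gamma_0$ small and $(\gamma,\delta)$ in an open dense subset of $\{-\gamma_0<\gamma<0,\ 0<\delta<\gamma^2\}$, equation (6) is steerable in $\mathcal X^0$, with observable $\int|B|^2$.*

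Let $s=\operatorname{sech}x$. Equation (6) has the Hocking–Stewartson pulse $Q=s^\nu$ as an equilibrium. The linearization is $A=d_1\mathcal L$, where
$$\mathcal Lv=v''-\nu^2v+\mathcal Vv,\qquad \mathcal Vv=G(2s^2v+Q^2\bar v).$$
At $\gamma=0$, $\mathcal L$ acts on real and imaginary parts by $L_+=\partial^2-1+6s^2$ and $L_-=\partial^2-1+2s^2$.

### 5.1 The adjoint kernel

For small $\gamma$, the kernel of $\mathcal L$ is spanned by $Q'$ and $iQ$. The transpose for the pairing $\langle f,g\rangle=\operatorname{Re}\int fg$ is
$$\mathcal L^T\psi=\psi''-\nu^2\psi+2Gs^2\psi+\bar G\bar Q^2\bar\psi .$$
Its kernel is spanned by an odd and an even function, analytic in $\gamma$:
$$\psi_o=s'+i\gamma f+O(\gamma^2),\qquad \psi_e=i(s+i\gamma h)+O(\gamma^2).$$
The first-order equations are
$$L_-f=(2-3s^2+4s^2\log s)s',\qquad L_+h=2s-9s^3-4s^3\log s,$$
and direct differentiation verifies the solutions
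$$f=2xs+2s'-s'\log s,\qquad h=2xs'-s-s\log s .$$
As $x\to+\infty$ we have $\psi_{o,e}\sim p_{o,e}e^{-\nu x}$. The constants are analytic in $\gamma$, since $2\nu p=\int e^{\nu x}\mathcal V^T\psi$. Using $\log s=\log2-x+o(1)$ we read off
$$p_o=-2\big(1+i\gamma(2-\log2)\big)+O(\gamma^2),\qquad p_e=2i\big(1-i\gamma(1+\log2)\big)+O(\gamma^2). \tag{9}$$
Since $\mathcal L(ixQ)=2iQ'$, the integral $\int\psi_oQ'=\frac23+O(\gamma)$ is real. Also $\int\psi_e\,iQ=-2+4i\gamma+O(\gamma^2)$. As $\bar d_1=\sin\delta-i\cos\delta$,
$$m_o:=\langle\psi_o,\bar d_1Q'\rangle=(\tfrac23+O(\gamma))\sin\delta>0,\qquad m_e:=\langle\psi_e,\bar d_1iQ\rangle=4\gamma+O(\gamma^2)<0. \tag{10}$$
In particular, $0$ is a semisimple double eigenvalue of $A$.

### 5.2 There is no other imaginary spectrum

The essential spectrum of $A$ is $\{-d_1(K^2+\nu^2):K\in\mathbb R\}$ and its conjugate, which lie in the open left half-plane. Suppose $i\omega$ is an eigenvalue, with $\omega>0$. The complexified equations are
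$$\begin{aligned}v_1''-(\nu^2+\omega e^{i\delta})v_1&=-G(2s^2v_1+Q^2v_2),\\ v_2''-(\bar\nu^2-\omega e^{-i\delta})v_2&=-\bar G(2s^2v_2+\bar Q^2v_1),\end{aligned}$$
and $v$ decays exponentially. Normalize $\int s^2|v|^2=1$. The first equation gives $\|v_1\|_2\le C$. Multiply the equations by $\bar v_1$ and $\bar v_2$, integrate, add, and take imaginary parts:
$$(\omega\sin\delta+2\gamma)\|v_1\|_2^2+(\omega\sin\delta-2\gamma)\|v_2\|_2^2=6\gamma\int s^2(|v_1|^2-|v_2|^2).$$
Since $\gamma<0$, this gives $\|v_2\|_2\le C$ uniformly in the parameters. The Green functions of the left sides are $O(\omega^{-1/2})$ for large $\omega$, so the normalization forces $\omega\le C$.

Suppose such eigenvalues exist along a sequence $\gamma\to0$. Then a subsequence of the $v$ converges locally to a nonzero $L^2$ eigenfunction at $\gamma=\delta=0$, and $f=v_1-v_2$ satisfies $L_+L_-f=\omega^2f$. With $S=\partial+\tanh x$ one has the identity
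$$S^2L_+L_-=(\partial^2-1)^2S^2$$
of Chang, Gustafson, Nakanishi and Tsai; see [M, §2.3]. Since $(\partial^2-1)^2$ has no $L^2$ eigenfunctions, $S^2f=0$. Thus $f\in\operatorname{span}(s,xs)\subset\ker L_+L_-$, and the limiting $\omega$ is $0$.

At $\gamma=\delta=0$, the eigenvalue $0$ is isolated and has algebraic multiplicity two in each parity class [We]. After perturbation, each class has two eigenvalues near $0$. One of them is $0$, so the other is real by conjugation symmetry. This contradicts the existence of small nonzero imaginary eigenvalues.

### 5.3 Sixteen pulses

Let $\mathcal C(B)=d_1G|B|^2B$. Take a smooth partition of unity $\chi_1,\dots,\chi_{16}$ with transitions of unit width at the points $(j+\frac12)\varrho$. If
$$\partial_tB_j=d_1(\partial^2-\nu^2)B_j+\mathcal C(B_j)+\chi_j\Big[\mathcal C\Big(\sum_lB_l\Big)-\sum_l\mathcal C(B_l)\Big],$$
then $B=\sum B_j$ solves (6). A forcing in (6) can be placed in the equation for $B_1$. So it suffices to show that this system is steerable.

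For $y_j=(x_j,\theta_j)$ let $Q_{y_j}=e^{i\theta_j}Q(\cdot-x_j)$. Let $A_{y_j}$ be the linearization there, and $\Pi_{y_j}$ the spectral projection onto its kernel. Write $B_j=(Q_{y_j}+\mu v_j)(\cdot-j\varrho)$ with $v_j\in\mathcal X^0$, and define the motion of $y_j$ by
$$\partial_tQ_{y_j}=\mu\Pi_{y_j}v_j .$$
Then
$$\dot v_j=(A_{y_j}-\Pi_{y_j})v_j+e^{i\theta_j}(d_1\mathcal V\mathsf t_j)(\cdot-x_j)+o(1),\qquad \mathsf t_j=2^\nu(R_j^+e^{\nu x}+R_j^-e^{-\nu x}).$$
To check the error, use the coordinate $x$ centred at $j\varrho$, on the support of $\chi_j$. The terms linear in the tail of a neighbouring pulse give $\mathcal V\mathsf t_j$. The other products of pulses contribute $O(\varrho^2e^{-\varrho/2})$. Terms containing $v_l$ with $l\neq j$ contribute $O(\varrho^{-2})$, thanks to the weight. The remaining terms in $v_j$ are exponentially small. The same bounds hold for first derivatives in $(y,v)$.

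By §§5.1–5.2, the operator $A_{y_j}-\Pi_{y_j}$ satisfies the hypotheses of Lemma 3. In the frame of the $j$-th pulse, the reduced system is determined by
$$\mathcal Lv_j=\bar d_1(i\dot\theta_jQ-\dot x_jQ')-\mathcal V\mathsf t_j. \tag{11}$$
For $\psi\in\ker\mathcal L^T$, integration by parts gives $\langle\psi,\mathcal V\mathsf t\rangle=\operatorname{Re}[\mathsf t'\psi-\mathsf t\psi']_{-\infty}^{\infty}$. Pairing (11) with $\psi_o$ and $\psi_e$ therefore yields $\mathcal S_{16}$, with
$$a=-2^{1+\nu}\nu p_o/m_o,\qquad b=i2^{1+\nu}\nu p_e/m_e .$$
By (9) and (10), $\arg a=O(\gamma)$, $b=-(2+o(1))/\gamma$, and
$$\hat b=m(1+ik\gamma),\qquad m>0,\qquad k=-3+O(\gamma).$$
Here $k$ depends only on $\gamma$. For fixed $\gamma$, $m$ is analytic in $\delta$, and it is nonconstant because it tends to $0$ with $\delta$.

We next compute the mass. As $\varrho\to\infty$,
$$\int|B|^2=32+2\mu\sum_j\operatorname{Re}\int\overline{Q_{y_j}}v_j+(\text{overlaps of neighbours})+o(\mu).$$
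In the sum only the even part of (11) matters. As $\gamma\to0$, this part is dominated by $\dot\theta_j=\operatorname{Im}b(R_j^++R_j^-)$, because $b$ is of order $1/\gamma$. We have $L_+^{-1}s=\frac12(s+xs')$ and $\int s(s+xs')=1$. So the $j$-th term contributes $\mu\operatorname{Re}c_1(R_j^++R_j^-)$, with $c_1=(2i+o(1))/\gamma$.

For the overlaps, use the symmetry $x\mapsto r-x$ and the expansion $2^\nu\bar Qe^{\nu x}=4e^{2i\gamma x}\mathbf 1_{x>0}+O(e^{-2|x|})$. They give
$$\int\bar Q(x)Q(x-r)\,dx=2\operatorname{Re}\int_{-\infty}^{r/2}\bar Q(x)Q(x-r)\,dx=2\operatorname{Re}(c_2e^{-\nu r})+o(e^{-r}),$$
with a constant $c_2=2i/\gamma+O(1)$. So the reduced observable is that of $\mathcal S_{16}$, with
$$c=c_1+2c_2=(6i+o(1))/\gamma .$$
In particular $\hat c$ is asymptotically imaginary.

*Proof of Proposition 7.* Apply (8) twice. To leading order in $\gamma$,
$$(m,-3)\mapsto(-3m,7)\mapsto(-21m,-13).$$
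So the resulting system $\mathcal S_4$ has $m''k''>0$ and $\operatorname{Im}\hat c''\ne0$. The condition that its Melnikov integrals are nonzero is open in $(\gamma,\delta)$. By Lemma 4, for each small $\gamma$ it fails only on a discrete set of $\delta$. When it holds, Proposition 5 makes $\mathcal S_4$ steerable. Lemma 6 then does the same for $\mathcal S_8$ and $\mathcal S_{16}$, and Lemma 3 for (6). ∎

## 6. A lattice of clusters

Fix $(\alpha,\beta)$ as in §2 such that (4) is steerable, with the constants of Definition 2. Take $q=q_c-\varepsilon^2$, and evaluate $V$, $D_0$ and the coefficients of (3) at this $q$. The rotating frame is absorbed by changing $\operatorname{Im}\sigma$ and by changing $\omega_c$ by $O(\varepsilon^2)$. From now on $o(1)$ refers to $\varepsilon\to0$. We use three scales:

- the *spacing* $\ell$ of the clusters, any number in $[\varepsilon^{-4},2\varepsilon^{-4}]$;
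- *blocks* of time of length $t_b=T\varepsilon^{-2}$;
- *epochs* of length $\tau\sim\ell|\log\varepsilon|$, a multiple of $3t_b$.

Note that $t_b\ll\sqrt\tau\ll\ell\ll\tau$. Put $\varpi_j(x)=\langle\varepsilon(x-j\ell)\rangle^{-2}$ and $\mathsf d(x)=\varepsilon^{-1}+\operatorname{dist}(x,\ell\mathbb Z)$.

### 6.1 Linear estimates

Fix even smooth cutoffs $\chi,\tilde\chi$ of small support, with $\chi=1$ near $0$ and $\tilde\chi=1$ on $\operatorname{supp}\chi+\operatorname{supp}\chi$. With $D=-i\partial_x$, define $P$ by
$$1-P=\chi(D-k_c)E(D)E^*(D)+\text{c.c.}$$
By Lemma 1, $e^{tL}$ is the sum of a phase part, a critical part of norm at most $Ce^{-\varepsilon^2t/C}$ on $L^\infty$, and an exponentially damped parabolic part.

Let $\mathsf g$ be the heat kernel of $D_0\partial_x^2$, and let $\Gamma(t,x)=t^{-1/2}(1+|x-Vt|/\sqrt t)^{-10}$. Integration by parts in $k$ shows that, for $t\geq1$, the kernel of $e^{t\lambda_0(D)}$, cut off near $k=0$, is
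$$\mathsf g(t,x-Vt)+O(t^{-1/2}\Gamma). \tag{12}$$
A multiplier vanishing at $k=0$, such as $J(k)E_0(k)$, gains a factor $t^{-1/2}$. Hence, in the sup norm,
$$\|Je^{tL}f\|\le C\|Jf\|,\qquad \|Je^{tL}f\|\le C(t^{-1/2}+e^{-\varepsilon^2t/C})\|f\|. \tag{13}$$
Because $V\ne0$, for $t\ge1$ we have
$$\int_0^t\Gamma\,ds\le C(1+|x|/t)^{-2},\qquad \int_0^ts^{-1/2}\Gamma\,ds\le C|x|^{-1/2}(1+|x|/t)^{-2}.$$
So if $|F|\le\sum_j\varpi_j$, the response $\mathcal I=\int_0^te^{(t-s)L}PF\,ds$ satisfies
$$|\mathcal I|\le C\varepsilon^{-1}(1+t/\ell),\qquad |J\mathcal I|\le C\varepsilon^{-1}(1+t/\ell)\,\mathsf d^{-1/2}. \tag{14}$$

### 6.2 An exact decomposition

Let $B_j$, $j\in\mathbb Z$, be functions of the slow variables $X=\varepsilon(x-j\ell)$ and $S=\varepsilon^2t$. Put
$$z_j=\varepsilon e^{i\vartheta_j}\chi(\varepsilon D_X)B_j,\qquad \vartheta_j=k_c(x-j\ell)+\omega_ct,\qquad w_j=(E(D)z_j+\text{c.c.})+w_j^{(2)},$$
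with $w_j^{(2)}$ given by (3). We seek $w=\sum_jw_j+W$. Imaginary constants are invisible to $J$, so we treat $W$ and the sum modulo such constants. The constant in $w$ is then fixed by (2) and the initial value.

Take a smooth partition of unity $\chi_j=\chi_0(\cdot-j\ell)$ with $\chi_0$ supported in $|x|\le2\ell/3$. Put $\mathcal R_j=\chi_j[N(Jw)-N(JW)]$. Let $\Lambda_0(K)=-\sigma-d_*K^2$ and
$$\Lambda_\varepsilon=\Lambda_0+\tilde\chi(\varepsilon K)\big[\varepsilon^{-2}(\lambda_1(k_c+\varepsilon K)-i\omega_c)-\Lambda_0\big].$$
Then $w$ solves (2) whenever
$$\begin{aligned}\partial_SB_j&=\Lambda_\varepsilon(D_X)B_j+\varepsilon^{-3}e^{-i\vartheta_j}\tilde\chi(D-k_c)E^*(D)\mathcal R_j,\\ \partial_tW&=LW+N(JW)+\sum_j\big[P\mathcal R_j-(\partial_t-L)w_j^{(2)}\big].\end{aligned} \tag{15}$$
Here $\partial_tw_j^{(2)}$ is expressed through the first equation. We use the norms
$$\|B\|_*=\sup_j\|B_j\|_{\mathcal X^{21/10}},\qquad \|W\|_*=\varepsilon^{-9/4}\sup_{t\ge0}\|Je^{tL}W\|_\infty .$$
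By (13), the second is equivalent to $\varepsilon^{-9/4}\|JW\|_\infty$. It is not increased by $e^{tL}$. The following estimates hold on bounded sets for these norms, and also for the Lipschitz constants.

On the support of $\chi_j$ we have $\sum_{l\ne j}|Jw_l|\le C\varepsilon^7\le C\varepsilon\varpi_j$. Where $\chi_j\neq1$ we have $|Jw_j|\le C\varepsilon^7$. Hence
$$\mathcal R_j=N(Jw_j)+O(\varepsilon^{13/4}\varpi_j).$$
The filter $\tilde\chi(D-k_c)$ annihilates the terms of $N(Jw_j)$ that are quadratic in $z_j$, and the nonresonant cubic terms. By the definition of $g$, the first equation of (15) becomes
$$\partial_SB_j=\Lambda_\varepsilon B_j+g|B_j|^2B_j+\mathcal E_j. \tag{16}$$
The error $\mathcal E_j$ is $(\tilde\chi(\varepsilon D_X)-1)g|B_j|^2B_j$ plus a term of size $O(\varepsilon^{1/4})$ in $\mathcal X^0$ with frequencies $O(1/\varepsilon)$. By Bernstein's inequality, $\mathcal E_j=O(\varepsilon^{1/20})$ in $\mathcal X^{1/5}$. The symbol $\Lambda_\varepsilon-\Lambda_0$ is $O(\varepsilon\langle K\rangle^3)$ and is supported in $|K|\le C/\varepsilon$. So it maps $\mathcal X^{21/10}$ to $\mathcal X^0$ with norm $O(\varepsilon^{1/10})$.

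By the choice of (3), the terms of order $\varepsilon^2$ cancel in the second equation of (15). Since $P$ acts as the identity on $w_j^{(2)}$, the $j$-th source is
$$P\mathcal G_j-i\frac\kappa V\int_{-\infty}^x\partial_t|z_j|^2,\qquad \mathcal G_j=O(\varepsilon^3\varpi_j),\quad \partial_t|z_j|^2=O(\varepsilon^4\varpi_j).$$
Apply the second bound of (14) to the first term. In the second term $J$ cancels the integration, and the first bound of (14) applies. Over a time $t$, the sources therefore contribute to $JW$ at most
$$C(1+t/\ell)\,(\varepsilon^2\mathsf d^{-1/2}+\varepsilon^3)\le C(1+t/\ell)\,\varepsilon^{5/2}. \tag{17}$$

### 6.3 One block

A *sheet* at a block boundary is a family of solutions of (15), defined from time $0$ up to that boundary and indexed by $\xi\in U^{\mathbb Z}$, whose final values satisfy:

- $B_j=\iota(\xi_j,\zeta_j(\xi))$, with each $\zeta_j$ being $2K$-Lipschitz for the sup metric;
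- $B$ has norm and Lipschitz constant at most $K_1$ for $\|\cdot\|_*$;
- $W$ is $1$-Lipschitz for $\|\cdot\|_*$.

**Lemma 8.** *Let $K_1$ be large and then $\varepsilon$ small. Take a sheet with $\|W\|_*\le1$ at its final time, and any signs $o_j$. Then a subfamily extends over the next block to a sheet. During that block $\|W\|_*\le2$, $\|B\|_*$ is bounded, and each $B_j$ satisfies (S3) with sign $o_j$. The old parameter is a $\frac14$-Lipschitz function of the new one.*

*Proof.* Cut off the cubic term in (16) outside a disc that contains all values taken in the moves. The semigroups $e^{S\Lambda_\varepsilon}$ are uniformly parabolic. They map $\mathcal X^{1/5}$ to $\mathcal X^{21/10}$ with norm $O(S^{-19/20})$, which is integrable. So for every $\xi$ the truncated system has a solution on the block, bounded and Lipschitz in $\xi$ for the norms $\|\cdot\|_*$. Indeed, by (13) and (17), $W$ differs from its free evolution by $O(\varepsilon^{1/4})$, in norm and in Lipschitz constant. Each $B_j$ solves the truncated equation (4) with forcing
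$$e_j(\xi)=(\Lambda_\varepsilon-\Lambda_0)B_j+\mathcal E_j,$$
which is $o(1)$ in $\mathcal X^0$, together with its Lipschitz constant.

For each $j$ take the move with sign $o_j$ and base point $\zeta_j(0)$. It is defined at every $\zeta_j(\xi)$, because $2K\operatorname{diam}U<1$. Let $\Xi_j$ denote its output $\xi$. Given $\xi'\in U^{\mathbb Z}$, solve
$$\xi_j=\Xi_j\big(\xi_j',\zeta_j(\xi),e_j(\xi)\big),\qquad j\in\mathbb Z.$$
By (S2), the right side is a contraction of $U^{\mathbb Z}$ with constant $2K\lambda+o(1)<\frac12$. At the fixed point, $B_j$ and the solution given by the move solve the same initial value problem. So they coincide, and the cutoff is inactive. Moreover
$$|\Delta\xi|\le2\lambda|\Delta\xi'|\le\tfrac14|\Delta\xi'|,\qquad |\Delta\zeta'|\le\big(K(1+4K\lambda)+o(1)\big)|\Delta\xi'|\le2K|\Delta\xi'| .$$
The new $W$ has Lipschitz constant at most $\frac14+o(1)$.

Finally, (S1) bounds the paths $B_j$ and their Lipschitz constants in $\mathcal X^0$, independently of $K_1$. Parabolic smoothing in (16), first to $\mathcal X^1$ and then to $\mathcal X^{21/10}$, gives bounds at the final time. These are independent of $K_1$ up to $o(1)$. Choose $K_1$ larger than them. ∎

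To obtain a sheet at $t=0$, fix an unforced move and a point $\zeta$ in its domain. Let $B_j(0)$ be the endpoint of this move with final parameter $\xi_j$. These endpoints are smooth. Put
$$W(0)=-i\frac\kappa V\sum_j\Big(\int|z_j|^2\Big)\,\mathsf s\Big(\frac{x-j\ell}{\ell}\Big),$$
where $\mathsf s$ is a smooth step from $0$ to $1$ on $[-\frac14,\frac14]$. Each term compensates the step in the corresponding $w_j^{(2)}$. Summing in pairs, we get $w(0)=O(\varepsilon)$. Also $JW(0)=O(\varepsilon^5)$.

### 6.4 Controlling the phase

To iterate Lemma 8 we must keep $\|W\|_*\le1$. Define the long-wave phase and its normalized deviation by
$$\Phi=\tilde\chi(D)E_0^*(D)w,\qquad \Psi=\frac{\Phi-\kappa\varepsilon\bar Mt/\ell}{\kappa\varepsilon M_0\tau/\ell}.$$
This uses $\kappa\neq0$. At $t=0$ we have $\Psi=o(1)$. The next two lemmas concern solutions obtained by repeated use of Lemma 8.

**Lemma 9.** *Suppose $\|\Psi\|_\infty\le\frac15$ at the start of every epoch so far. Then*
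$$|JW|\le\tilde O(\varepsilon^2\mathsf d^{-1/2}+\varepsilon^3). \tag{18}$$
*In particular $\|W\|_*\le1$.*

*Proof.* Apply Duhamel's formula from the start $t_0$ of the preceding epoch. During the first epoch start from $0$, where $JW=O(\varepsilon^5)$.

After a time at least $\tau$, only the phase part of $W(t_0)$ survives, up to $O(\varepsilon^\infty)$. Its image under $J$ is a smooth multiplier applied to
$$\partial_x\Phi-\sum_j\tilde\chi(D)E_0^*\partial_xw_j .$$
The function $\Phi(t_0)$ is a constant plus $\tilde O(\varepsilon)$, and the $j$-th term of the sum is $O(\varepsilon^2\varpi_j)$. By (12), both contribute $\tilde O(\varepsilon\tau^{-1/2})=\tilde O(\varepsilon^3)$.

The sources contribute (17). By (13), the term $N(JW)$ contributes $\tilde O(\varepsilon^{-2})\sup|JW|^2$. The bound $|JW|\le2\varepsilon^{9/4}$ from Lemma 8 now gives $|JW|=\tilde O(\varepsilon^{5/2})$ at all times so far. Inserting this improved bound gives (18). ∎

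So once an epoch has begun under this hypothesis, it can be completed with any signs. Group the blocks in triples. For cluster $j$ and triple $l$ we use the signs
$$(o_{j,l},\ b_{j,l},\ -b_{j,l}),$$
where the *bits* $b_{j,l}=\pm1$ are prescribed arbitrarily.

**Lemma 10.** *Suppose the hypothesis of Lemma 9 holds for the whole sheet at the start $t_0$ of an epoch. For any bits, the controls $o_{j,l}$ can be chosen so that $\|\Psi(t_0+\tau)\|_\infty\le\frac15$ for the whole resulting sheet.*

*Proof.* By (2) and the definition of $\kappa$,
$$\Phi_t=\lambda_0(D)\Phi+\kappa\sum_j|z_j|^2+O\Big(\varepsilon^3\sum_j\varpi_j\Big)+\tilde\chi(D)E_0^*N(JW). \tag{19}$$
By (18), the last two terms are bounded by a fixed $\ell$-periodic function whose integral over a period is $\tilde O(\varepsilon^2)$. As in (14), over an epoch they change $\Phi$ by $\tilde O(\varepsilon^2)$, and hence $\Psi$ by $o(1)$.

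*Step 1: $\Psi(t_0)$ is almost independent of $\xi$.* This is clear if $t_0=0$. Otherwise, by Lemma 8, two solutions in the sheet were within $C4^{-l}$ of each other $l$ blocks earlier. So the initial data and the sources before time $t_0-\varepsilon^{-3}$ produce an exponentially small difference in $\Phi(t_0)$. By (14), the later sources contribute $O(\varepsilon)$ to each solution. Thus $\Psi(t_0)=\Psi_*+o(1)$, where $\Psi_*$ is the value for $\xi=0$.

*Step 2: the controls.* Measure time from $t_0$, and put
$$f_j(t)=-\big(\mathsf g(t)*\Psi_*\big)(j\ell-Vt),\qquad |f_j|\le\tfrac15 .$$
Let $o_j(t)$ be the sign in force for cluster $j$ at time $t$. Over triple $l$ it integrates to $o_{j,l}t_b$, while $|f_j|$ integrates to at most $\frac35t_b$. Choose each $o_{j,l}$ opposite in sign to the accumulated discrepancy. Then
$$\int_0^t(o_j-f_j)=O(t_b).$$
Together with (S3), this shows that
$$M_0^{-1}\int|B_j|^2dX=\bar M/M_0+f_j+\theta_j+\dot r_j,\qquad |\theta_j|\le\tfrac1{10},\quad r_j=O(t_b). \tag{20}$$

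*Step 3: the response.* Fix $x$ and a small $\eta>0$. By (12), the free evolution contributes $\psi+o(1)$ to $\Psi(\tau,x)$, where
$$\psi=(\mathsf g(\tau)*\Psi_*)(x-V\tau).$$
By (14), sources at times within $\eta\tau$ of either end of the epoch contribute $O(\eta)+o(1)$. At the other times we use (12). We may replace $|z_j|^2$ by a point mass at $j\ell$, since its width $\varepsilon^{-1}$ is $o(\sqrt\tau)$. Up to $o(1)$, these sources contribute
$$\frac\ell\tau\sum_j\int_{\eta\tau}^{(1-\eta)\tau}\mathsf k_j(t)\,M_0^{-1}\int|B_j|^2dX\,dt,\qquad \mathsf k_j(t)=\mathsf g\big(\tau-t,\ x-j\ell-V(\tau-t)\big).$$
Each $\mathsf k_j$ is a positive bump of width $O(\sqrt\tau)$, centred at $t_j=\tau-(x-j\ell)/V$. The centres are $\ell/V$ apart. So $(1-2\eta+o(1))V\tau/\ell$ bumps lie well inside the interval of integration, and the others contribute $o(1)$ in total.

Each interior bump has integral $1/V+o(1)$ and total variation $O(\tau^{-1/2})$. Integrating by parts, $\int\mathsf k_j\dot r_j=O(t_b\tau^{-1/2})=o(1)$. Next substitute $y=j\ell-Vt$, and freeze the time arguments of the heat kernels at $t_j$. This gives
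$$\int\mathsf k_jf_j\,dt=-\frac1V\int\mathsf g(\tau-t_j,x-V\tau-y)\,(\mathsf g(t_j)*\Psi_*)(y)\,dy+o(1)=-\frac\psi V+o(1).$$
Insert (20) and sum over $j$. The constant $\bar M/M_0$ cancels the drift in the definition of $\Psi$. The terms $f_j$ cancel the free evolution $\psi$. The terms $\theta_j$ contribute at most $\frac1{10}+o(1)$. Hence, uniformly in $x$,
$$|\Psi(\tau,x)|\le\tfrac1{10}+O(\eta)+o(1)\le\tfrac15 .\qquad∎$$

## 7. Proof of the theorem

By (5) and analyticity, the map $(1/\alpha,\beta)\mapsto(\delta,\gamma)$ is a local diffeomorphism near $1/\alpha=0$. For $\beta>\beta_0$ and $\alpha>\alpha_0(\beta)$, its values lie in the region of Proposition 7. So (4) is steerable for an open dense set of these parameters. Fix such a pair $(\alpha,\beta)$ and a small $\varepsilon$.

By induction, Lemmas 8–10 give, for every array of bits, solutions of (1) on arbitrarily long time intervals. They are uniformly bounded, because $\operatorname{Re}w=O(\varepsilon)$.

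Suppose two arrays differ at $(j,l)$. By (S3), the averages of $\int|B_j|^2$ over the middle block of triple $l$ differ by at least $M_0$. Both amplitudes are bounded in $\mathcal X^{21/10}$. So at some time in that block they differ by a fixed amount on an $X$-interval of fixed length, within a fixed distance of $0$. There
$$\log|u|=\log\sqrt\rho+\operatorname{Re}\big((1+\bar\eta)z_j\big)+O(\varepsilon^2),$$
where $\eta=O(1/\alpha)$ is the constant from §2, and the carrier $e^{i\vartheta_j}$ takes every phase on that interval. Thus the two moduli $|u|$ differ by at least $c\varepsilon$ somewhere in the space-time cell $(j,l)$.

(a) In the original frame the cells are parallelograms of area $3\ell t_b$ that tile the plane. A large rectangle $[0,\Lambda]\times[0,T']$ contains $(1-o(1))\Lambda T'/(3\ell t_b)$ of them. Prescribe the bits in these cells in all possible ways. Start the construction further and further in the past, and continue it further and further into the future.

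By parabolic regularity, a subsequence of each of these finitely many sequences of solutions converges locally uniformly to a solution bounded on $\mathbb R^2$. The limits remain $c\varepsilon$-separated on the rectangle. Therefore
$$h_{\rm top}\ge\frac{\log2}{3\ell t_b}>0 .$$

(b) Let $\varepsilon_0$ be small. For every large $\Lambda$ we can choose $\varepsilon\in[\varepsilon_0/2,\varepsilon_0]$ with $q\Lambda\in2\pi\mathbb Z$, and then $\ell\in[\varepsilon^{-4},2\varepsilon^{-4}]$ with $N=\Lambda/\ell$ an integer. The construction commutes with translation by $\ell$. So bits that are $N$-periodic in $j$, together with the final parameter $\xi=0$, give $\Lambda$-periodic solutions of (1). The same limiting argument gives topological entropy at least $N\log2/(3t_b)\ge c\Lambda$. ∎
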